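\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{Distribution of Unipotent Orbits along Split Polynomials and Product Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(u_t)$ be a unipotent flow on a finite volume quotient of a semisimple Lie group, and let $x$ be any point with dense orbit. We prove an averaged form of the Margulis--Shah conjecture in every degree $k\geq 2$: the orbit of $x$ equidistributes along
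\[
n(n+h_1)\cdots(n+h_{k-1}),\qquad n\leq N,
\]
for all but $o(N^{k-1})$ of the integer shifts $1\leq h_i\leq N$. An analogous statement holds when $n$ runs over the primes.

We also show that, for $f$ of mean zero and arbitrary bounded coefficients,
\[
\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_n f(u_{mn}x)=o(MN)
\]
as $M,N\to\infty$, with no restriction on the relative size of $M$ and $N$. In particular, the orbit equidistributes along almost all progressions $d,2d,\dots,Nd$ with $d\leq D$, however large $D$ is. The proofs use no effective equidistribution. They combine Ratner's theorems with the distribution of $\Omega(n)$ on the multiplication table.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group, $\Gamma\subset G$ a lattice, and $\mu_X$ the Haar probability measure on $X=G/\Gamma$. Let $(u_t)_{t\in\R}$ be an $\Ad$-unipotent one-parameter subgroup of $G$. By Ratner's theorem \cite{Ratner}, every dense orbit of $(u_t)$ equidistributes with respect to $\mu_X$. We ask what remains of this when the orbit of one given point is observed only along an arithmetic sequence of times. The basic example is the horocycle flow on a quotient of $SL(2,\R)$, where the dense orbits are exactly the non-periodic ones.

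The answer depends on the sequence. Write $\Omega(n)$ for the total number of prime factors of $n$. Bergelson and Richter \cite{BR} proved that orbits of compact uniquely ergodic systems equidistribute along $\Omega(n)$, while Kanigowski and Loyd \cite{KL} showed that this fails for every non-periodic horocycle orbit in a non-compact quotient. For polynomial and prime times, a conjecture of Margulis and Shah (see \cite{Shah, SU, FKR}) predicts that no such failure occurs.

Bourgain's ergodic theorem \cite{Bourgain} gives equidistribution along polynomials for almost every point, and Katz \cite{Katz} bounded the dimension of the exceptional set. Much less is known for a given point. Venkatesh \cite{Venkatesh} proved that compact horocycle flows equidistribute along $n^{1+\delta}$ for small $\delta>0$; see also \cite{TV, FFT, Streck}. In the non-compact case, Kanigowski and Radziwi\l\l{} \cite{KR} proved density along $n^{2-\delta}$. These results stop short of degree two. Our first main result applies to every degree, every unipotent flow on $X$ and every dense orbit, at the cost of excluding a small proportion of the polynomials. We write $[N]=\{1,\dots,\lfloor N\rfloor\}$.

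\begin{theorem}\label{thm:poly}
Let $x\in X$ have dense $(u_t)$-orbit and let $k\geq 2$.
\begin{enumerate}
\item[(i)] There are sets $\mathcal H_N\subseteq [N]^{k-1}$ with $|\mathcal H_N|\sim N^{k-1}$ such that, for every $f\in C_b(X)$,
\[
\lim_{N\to\infty}\max_{h\in\mathcal H_N}\Big|\frac1N\sum_{n\leq N}f\big(u_{n(n+h_1)\cdots(n+h_{k-1})}x\big)-\mu_X(f)\Big|=0.
\]
\item[(ii)] There are sets $\mathcal H'_N\subseteq [N]^{k}$ with $|\mathcal H'_N|\sim N^{k}$ such that, for every $f\in C_b(X)$,
\[
\lim_{N\to\infty}\max_{h\in\mathcal H'_N}\Big|\frac1{\pi(N)}\sum_{p\leq N}f\big(u_{(p+h_1)\cdots(p+h_{k})}x\big)-\mu_X(f)\Big|=0,
\]
where $p$ runs over the primes.
\end{enumerate}
\end{theorem}

Each polynomial in (i) samples only $N$ points of an orbit segment of length about $N^k$. The averaging over shifts is in the spirit of the averaged Chowla conjecture of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT}, although our shifts are much longer than theirs. The family is nevertheless thin. Its polynomials have no free constant term, so the mean ergodic theorem does not apply. Moreover, by Erd\H{o}s's theorem on the multiplication table \cite{Erdos, Ford}, all of them together take only $o(N^k)$ distinct values.

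Our second main result concerns bilinear, or Type II, sums. Sarnak and Ubis \cite{SU} identified these as the obstacle to understanding horocycle orbits at prime times. Bourgain, Sarnak and Ziegler \cite{BSZ}, and then Peckner \cite{Peckner}, treated the correlations that arise when one variable is bounded. For certain arithmetic quotients of $SL(2,\R)$, Forni, Kanigowski and Radziwi\l\l{} \cite{FKR} used the effective theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} to let one variable grow like a small power of the other. We obtain cancellation in all ranges, including $M=N$.

\begin{theorem}\label{thm:bilinear}
Let $x\in X$ have dense $(u_t)$-orbit and let $f\in C_b(X)$ satisfy $\mu_X(f)=0$. Then
\[
\lim_{\min(M,N)\to\infty}\ \sup_{|\alpha_m|,|\beta_n|\leq1}\Big|\frac1{MN}\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_nf(u_{mn}x)\Big|=0.
\]
\end{theorem}

\begin{corollary}\label{cor:prog}
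Let $x\in X$ have dense $(u_t)$-orbit and let $f\in C_b(X)$.
\begin{enumerate}
\item[(i)] Fix $\delta>0$. If $A\subseteq[M]$ and $B\subseteq[N]$ satisfy $|A||B|\geq\delta MN$, then the average of $f(u_{mn}x)$ over $A\times B$ tends to $\mu_X(f)$ as $\min(M,N)\to\infty$, uniformly in $A$ and $B$.
\item[(ii)] We have
\[
\lim_{N\to\infty}\ \sup_{D\in\N}\ \frac1D\sum_{d\leq D}\Big|\frac1N\sum_{n\leq N}f(u_{dn}x)-\mu_X(f)\Big|=0.
\]
\end{enumerate}
\end{corollary}

Part (ii) says that dense unipotent orbits have level of distribution one, in a qualitative sense. The sampled orbits are also independent of every orbit sampled along $\Omega$.

\begin{corollary}\label{cor:omega}
Let $x$ and $f$ be as in Theorem \ref{thm:bilinear}. Let $S$ be a continuous map of a metric space $Y$, and let $y\in Y$ and $\psi\in C_b(Y)$. Fix $k\geq2$ and set $P_h(n)=n(n+h_1)\cdots(n+h_{k-1})$. Then
\[
\frac1{N^{k}}\sum_{h\in[N]^{k-1}}\Big|\sum_{n\leq N}f(u_{P_h(n)}x)\psi(S^{\Omega(P_h(n))}y)\Big|
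\quad\text{and}\quad
\frac1{DN}\sum_{d\leq D}\Big|\sum_{n\leq N}f(u_{dn}x)\psi(S^{\Omega(n)}y)\Big|
\]
tend to $0$ as $N\to\infty$ and as $\min(D,N)\to\infty$, respectively.
\end{corollary}

Thus, for typical $d$, the limit measures of $(u_{dn}x,S^{\Omega(n)}y)$ are the products $\mu_X\otimes\nu$, where $\nu$ lies in the set $Acc^\Omega(y)$ studied in \cite{KL}. Taking $S$ to be the rotation on two points shows that $f(u_{P_h(n)}x)$ is orthogonal to the Liouville function of $P_h(n)$ for almost all $h$.

We do not prove the Margulis--Shah conjecture for any individual polynomial. Theorem \ref{thm:bilinear} also comes without a rate, and so it does not yield equidistribution of $(u_px)$ along the primes.

Both theorems follow from a general criterion. We call a bounded sequence \emph{admissible} if it has polynomial complexity and its dilates by distinct large primes are almost orthogonal; see Definition \ref{def:adm}.

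\begin{theorem}\label{thm:criterion}
Let $a:\N\to\CC$ be admissible, let $g:\Z\to\CC$ be bounded, and set $b(t)=a(t)g(\Omega(t))$. Then, for every $k\geq2$,
\begin{align}
\sum_{h\in[N]^{k-1}}\Big|\sum_{n\leq N}b\big(n(n+h_1)\cdots(n+h_{k-1})\big)\Big|&=o(N^k),\label{eq:int}\\
\sum_{h\in[N]^{k}}\Big|\sum_{p\leq N}b\big((p+h_1)\cdots(p+h_{k})\big)\Big|&=o(N^k\pi(N)).\label{eq:prime}
\end{align}
If $a$ is doubly admissible, then as $\min(M,N)\to\infty$,
\begin{equation}\label{eq:bil}
\sup_{|\alpha_m|,|\beta_n|\leq1}\Big|\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_nb(mn)\Big|=o(MN).
\end{equation}
\end{theorem}

Orthogonality of prime dilates is the hypothesis in the criterion of K\'atai \cite{Katai} and Bourgain--Sarnak--Ziegler \cite{BSZ}. It is not sufficient on its own for Theorem \ref{thm:criterion}, as we show in Section \ref{ss:counter}.

The proofs use twice the fact that a typical product $t=mn$ has about $2\log\log t$ prime factors, and hence about $(\log t)^{\log4}$ divisors. At first this is an obstacle, since such integers have density zero and Ratner's theorem does not see them. We dominate the distribution of $mn$ by a short divisor sum, and then show that this sum cannot bias a sequence of polynomial complexity. Together with K\'atai's argument, this gives cancellation in the coordinate directions for the function $\Phi(m)=b(m_1\cdots m_k)$.

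The polynomial averages are averages of $\Phi$ in the direction $(1,\dots,1)$, and here the large number of divisors helps. Moving prime factors between $m_1$ and $m_2$ preserves $\Phi$ but changes the direction. Since $\log4>1$, there are typically many such moves that hardly change the size of $m_1$. Failure of cancellation in one direction would therefore force failure in many directions at once, which Plancherel's theorem forbids.

Several of the tools have well-known precedents. The use of a divisor sum as a majorant follows the transference philosophy of Green and Tao \cite{GT}. The truncated second moment in Lemma \ref{lem:table} is a standard device in the study of divisors \cite{HT, Ford}. The moment computation in Lemma \ref{lem:block} is modeled on Montgomery and Vaughan \cite{MV}, and moment bounds were played against word complexity by McNamara \cite{McNamara}.

\section{Preliminaries}

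\subsection{Notation}
We write $\E$ for the average over a finite set, so that $\E_{n\leq N}$ is the average over $[N]$. We also use $\E$ and $\PP$ for expectation and probability. The letters $p,\ell,\ell'$ denote primes. We write $\omega(t)$ for the number of distinct prime factors of $t$, $\tau(t)$ for its number of divisors, and $\Omega(t;y,z)$ for the number of its prime factors in $(y,z]$, with multiplicity. The distance from $\alpha\in\R$ to $\Z$ is $\|\alpha\|$.

\subsection{Admissible Sequences}
A bounded sequence $a:\N\to\CC$ has \emph{polynomial complexity with exponent $C$} if, for every $H\in\N$, there is a set $\mathcal W_H\subset\CC^H$ of size $O(H^C)$ such that every block $(a(t+1),\dots,a(t+H))$, $t\geq0$, lies within $O(1/H)$ of an element of $\mathcal W_H$ in the supremum norm. The implied constants may depend on $a$. We may assume that the elements of the sets $\mathcal W_H$ are uniformly bounded.

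Dilation preserves the exponent, since a block of $a(\ell\,\cdot)$ of length $H$ is contained in a block of $a$ of length $\ell H$. Exponents add under products. Hence all the sequences
\[
a_{\ell,\ell'}(t):=a(\ell t)\overline{a(\ell't)}
\]
have polynomial complexity with the same exponent $2C$.

We say that $a$ has \emph{mean $\beta$ along progressions} if $\E_{n\leq N}a(Wn+r)\to\beta$ for all integers $W\geq1$ and $r\geq0$.

\begin{defn}\label{def:adm}
A bounded sequence $a$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $a$ has polynomial complexity;
\item[(A2)] for all primes $\ell\neq\ell'$, the sequence $a_{\ell,\ell'}$ has a mean $\varphi(\ell,\ell')$ along progressions;
\item[(A3)] $\varphi(\ell,\ell')\to0$ as $\min(\ell,\ell')\to\infty$ with $\ell\neq\ell'$.
\end{enumerate}
It is \emph{doubly admissible} if, in addition, $a_{\ell,\ell'}-\varphi(\ell,\ell')$ is admissible for all $\ell\neq\ell'$.
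\end{defn}

\subsection{Primes and Prime Factors}
If $w:\N\to[0,1]$ is multiplicative and $Z\geq1$, then by \cite[Theorem 01]{HT} and Mertens' theorem,
\begin{equation}\label{eq:mean}
\sum_{n\leq Z}w(n)\ll Z\exp\Big(-\sum_{p\leq Z}\frac{1-w(p)}p\Big).
\end{equation}
We also use the following consequence of the theorems of Vinogradov and Siegel--Walfisz; see \cite[Chapter 3]{Vaughan}.

\begin{lemma}\label{lem:vino}
For every $\eps>0$ there is $B\in\N$ such that the following holds for all large $N$. If $|\E_{p\leq N}e^{2\pi ip\alpha}|>\eps$, then $\|q\alpha\|\leq B/N$ for some $q\in[B]$.
\end{lemma}

The next lemma is the form of the Tur\'an--Kubilius inequality used in K\'atai's argument.

\begin{lemma}\label{lem:TK}
Let $\eta\in(0,1)$ and $W,L\in\N$. There are finitely many numbers $L_i\geq L$, sets $\mathcal P_i$ of primes, and weights $w_i\geq0$ with $\sum w_i\leq2$, with the following properties. Each $\mathcal P_i$ is finite and contains at least $L$ primes, all larger than $L$ and congruent to $1$ modulo $W$. For all large $N$ and all $F:\N\to\CC$ with $|F|\leq1$,
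\[
\Big|\E_{n\leq N}F(n)\Big|\leq3\eta+\sum_iw_i\E_{n\leq N/L_i}\Big|\E_{\ell\in\mathcal P_i}F(\ell n)\Big|.
\]
\end{lemma}

\begin{proof}
For $i_0\leq i\leq i_1$, let $L_i=(1+\eta)^i$ and let $\mathcal P_i$ be the set of primes $\ell\equiv1\pmod W$ in $(L_i,L_{i+1}]$. By the prime number theorem in progressions, we can choose $i_0$ so that $L_i,|\mathcal P_i|\geq L$, and then $i_1$ so that $\sigma:=\sum_i\sum_{\ell\in\mathcal P_i}1/\ell\geq\eta^{-2}$. As $N\to\infty$,
\[
\E_{n\leq N}\Big|\frac1\sigma\sum_\ell 1_{\ell\mid n}-1\Big|^2\to\frac1{\sigma^2}\sum_\ell\frac1\ell\Big(1-\frac1\ell\Big)<\eta^2.
\]
Hence $\E_{n\leq N}F(n)$ is within $\eta+o(1)$ of $(\sigma N)^{-1}\sum_\ell\sum_{n\leq N/\ell}F(\ell n)$. For $\ell\in\mathcal P_i$, extending the inner sum to $n\leq N/L_i$ adds at most $\eta N/\ell+1$ terms, at a total cost of $\eta+o(1)$. The lemma follows with $w_i=|\mathcal P_i|/(\sigma L_i)$.
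\end{proof}

\section{Distribution of products}

This section contains the two technical results that let us average over the multiplication table.

\subsection{Domination by a Short Divisor Sum}

\begin{lemma}\label{lem:table}
For $\eps,\kappa\in(0,1)$ there is $C>0$ such that the following holds for all real $N\geq M\geq C$. Let $d$ be a random element of $[M^\kappa]$, chosen with probability proportional to $1/d$. Then, for every $F:\N\to[0,1]$,
\[
\E_{m\leq M}\E_{n\leq N}F(mn)\leq\eps+C\,\E_d\E_{j\leq MN/d}F(dj).
\]
\end{lemma}

\begin{proof}
Let $(m,n)$ be uniform in $[M]\times[N]$ and let $t=mn$. Let $r(t)$ be the number of such representations of $t$, and let $\tau_\kappa(t)$ be the number of divisors of $t$ up to $M^\kappa$. It suffices to show that, with probability at least $1-\eps$,
\begin{equation}\label{eq:major}
r(t)\ll_{\eps,\kappa}\frac{\tau_\kappa(t)}{\log M}.
\end{equation}
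Indeed, the pairs satisfying \eqref{eq:major} then contribute
\[
\ll_{\eps,\kappa}\frac1{MN\log M}\sum_{t\leq MN}\tau_\kappa(t)F(t)\leq\frac1{\log M}\sum_{d\leq M^\kappa}\frac1d\E_{j\leq MN/d}F(dj),
\]
as required. We prove \eqref{eq:major} in three steps, each of which discards an event of probability at most $\eps/3$.

\smallskip
\noindent\textbf{Step 1.} We show that $\tau_\kappa(t)\gg_{\eps,\kappa}2^{\Omega(t;1,M)}$. Let $z=M^\delta$, and let $t_0$ be the largest divisor of $t$ composed of primes up to $z$. By Mertens' theorems,
\[
\E\log t_0\ll\delta\log M,\qquad \E\,\Omega(t;z,M)\ll1+\log(1/\delta),\qquad \E(\Omega(t)-\omega(t))\ll1.
\]
Take $\delta$ small in terms of $\eps$ and $\kappa$. By Markov's inequality, outside an event of probability $\eps/3$ we have $t_0\leq M^\kappa$ and $\omega(t_0)\geq\Omega(t;1,M)-O_{\eps,\kappa}(1)$. The claim follows, since then $\tau_\kappa(t)\geq2^{\omega(t_0)}$.

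\smallskip
\noindent\textbf{Step 2.} Call $t$ \emph{regular} if
\[
\Omega(t;y,M)\geq\frac32\log\frac{\log M}{\log y}-K-2\qquad\text{for all }2\leq y\leq M.
\]
Let $y_i=M^{e^{-i}}$ for those integers $i\geq0$ with $y_i\geq2$. Applying \eqref{eq:mean} to $m$ and $n$ separately gives $\E\,(3/4)^{\Omega(t;y_i,M)}\ll e^{-i/2}$. Hence
\[
\PP\Big(\Omega(t;y_i,M)<\frac32i-K\Big)\ll(3/4)^K\big((4/3)^{3/2}e^{-1/2}\big)^i.
\]
Since $(4/3)^{3/2}<e^{1/2}$, the sum of these probabilities is at most $\eps/3$ for a suitable $K=K(\eps)$. If none of these events occurs, then $t$ is regular, as one sees by taking $i=\lfloor\log(\log M/\log y)\rfloor$.

\smallskip
\noindent\textbf{Step 3.} We claim that
\begin{equation}\label{eq:second}
\sum_{t\text{ regular}}r(t)^2\,2^{-\Omega(t;1,M)}\ll_K\frac{MN}{\log M}.
\end{equation}
Given this, Markov's inequality shows that $r(t)\ll_\eps2^{\Omega(t;1,M)}/\log M$ for regular $t$, outside an event of probability $\eps/3$. With Step 1, this proves \eqref{eq:major}.

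Every solution of $mn=m'n'$ can be written as
\[
m=d_1d_2,\qquad m'=d_1d_3,\qquad n=d_3d_4,\qquad n'=d_2d_4.
\]
Let $B\leq M$ be the power of $2$ with $B\leq\max(d_2,d_3)<2B$. Then $t=d_1d_2d_3d_4$, with
\begin{equation}\label{eq:ranges}
d_1\leq M/B,\qquad d_2\leq 2B,\qquad d_3\leq2B,\qquad d_4\leq N/B.
\end{equation}
Set $y=2\min(B,M/B)\in[2,2\sqrt M]$ and $\gamma=\frac32\log\frac32$. Let $w$ be the completely multiplicative function with $w(p)=\frac12$ for $p\leq y$, $w(p)=\frac34$ for $y<p\leq M$, and $w(p)=1$ for $p>M$. For regular $t$,
\[
2^{-\Omega(t;1,M)}=(2/3)^{\Omega(t;y,M)}w(t)\ll_K\Big(\frac{\log y}{\log M}\Big)^\gamma w(t).
\]
By \eqref{eq:mean}, the mean of $w$ over $[Z]$ is $O((\log y)^{-1/2})$ when $Z\geq y/2$. When $Z\geq\sqrt M$, we gain a further factor $(\log y/\log M)^{1/4}$. All four bounds in \eqref{eq:ranges} are at least $y/2$, and at least two of them are at least $\sqrt M$. So the contribution of $B$ to \eqref{eq:second} is
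\[
\ll_K\frac{MN}{(\log y)^2}\Big(\frac{\log y}{\log M}\Big)^{\gamma+1/2}.
\]
Each value $j=\lfloor\log_2y\rfloor$ arises from $O(1)$ choices of $B$. Since $\gamma>1/2$, the total is
\[
\ll_K\frac{MN}{(\log M)^{\gamma+1/2}}\sum_{1\leq j\ll\log M}j^{\gamma-3/2}\ll\frac{MN}{\log M}.\qedhere
\]
\end{proof}

We call a random positive integer $d$ \emph{$k$-spread} if $\PP(q\mid d)\leq\tau(q)^k/q$ for all $q\in\N$.

\begin{prop}\label{prop:dom}
For $k\geq2$ and $\eps,\kappa\in(0,1)$ there is $C>0$ with the following property. If $N_1,\dots,N_k\geq C$ and $T=N_1\cdots N_k$, then there is a $k$-spread random integer $d\leq T^\kappa$ such that, for every $F:\N\to[0,1]$,
\[
\E_{m_1\leq N_1}\cdots\E_{m_k\leq N_k}F(m_1\cdots m_k)\leq\eps+C\,\E_d\E_{j\leq T/d}F(dj).
\]
\end{prop}

\begin{proof}
By symmetry, assume that $N_1\geq\dots\geq N_k$. Lemma \ref{lem:table} replaces $m_1m_2$ by $d_2j$, where $d_2\leq N_2^\kappa$ and $j$ is uniform in $[N_1N_2/d_2]$. Since $N_1N_2/d_2\geq N_1\geq N_3$, we can apply the lemma again to the pair $(m_3,j)$, and so on. At each step we choose the error parameter small in terms of the constants already obtained.

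This gives the inequality with $d=d_2\cdots d_k$, where the $d_i\in[N_i^\kappa]$ are independent and chosen with probability proportional to $1/d_i$. We have $\PP(q\mid d_i)\leq1/q$. If $q\mid d$, then $q=q_2\cdots q_k$ with $q_i\mid d_i$, and $q$ has at most $\tau(q)^k$ such factorizations. Hence $d$ is $k$-spread.
\end{proof}

\subsection{Short Divisor Sums and Polynomial Complexity}
Let $c_q$ denote the Ramanujan sum. It is real, multiplicative in $q$, and periodic modulo $q$, with mean zero for $q>1$. We use the identities
\[
d\,1_{d\mid t}=\sum_{q\mid d}c_q(t),\qquad c_{p^\nu}(t)=p^\nu1_{p^\nu\mid t}-p^{\nu-1}1_{p^{\nu-1}\mid t}\quad(\nu\geq 1),
\]
and the bound $|c_q(t)|\leq\gcd(q,t)$.

\begin{lemma}\label{lem:block}
Let $a$ have polynomial complexity with exponent $C$, and let $K\geq\max(4,4C)$ be an even integer. Suppose that $1\leq Q\leq T^{1/(2K+1)}$, and set
\[
\mathcal G(t)=\sum_{Q<q\leq2Q}\gamma_qc_q(t),\qquad\text{where }\gamma_q\in\R,\ |\gamma_q|\leq1/q.
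\]
Then $\E_{t\leq T}\mathcal G(t)a(t)\ll_{a,K}Q^{-1/(9K)}$.
\end{lemma}

\begin{proof}
Let $H=\lfloor Q^{1/(2K)}\rfloor$. Implied constants may depend on $a$, $K$ and an arbitrarily small $\eps>0$. We first claim that, for $h_1,\dots,h_K\in[H]$,
\begin{equation}\label{eq:corr}
\E_{t\leq T}\prod_{i=1}^K\mathcal G(t+h_i)\ll
\begin{cases}
Q^{\eps-1/4}&\text{if some $h_i$ differs from all the others,}\\
Q^\eps&\text{in all cases.}
\end{cases}
\end{equation}
Expand the product. Each function $\prod_ic_{q_i}(t+h_i)$ is bounded by $(2Q)^K$ and has period at most $(2Q)^K$. We may therefore replace the average over $t\leq T$ by the mean over a period, with a total error $O(Q^{2K}/T)=O(1/Q)$.

By the Chinese remainder theorem, the absolute value of this mean, divided by $q_1\cdots q_K$, is the product over $p$ of the local factors
\[
\xi_p(\nu)=p^{-(\nu_1+\dots+\nu_K)}\Big|\E_t\prod_ic_{p^{\nu_i}}(t+h_i)\Big|,\qquad\text{where }p^{\nu_i}\,\|\,q_i.
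\]
Since $|c_{p^\nu}|\leq p^\nu$ and $\E|c_{p^\nu}|\leq2$, we have
\begin{equation}\label{eq:local}
\xi_p(\nu)\leq2p^{-\max_i\nu_i}.
\end{equation}
Thus the sum over the $q_i$ is at most $\prod_{p\leq2Q}(1+O(1/p))\ll Q^\eps$.

Now suppose that $\Delta=\prod_{i\geq2}(h_1-h_i)\neq0$. Consider a prime $p\nmid\Delta$ and a tuple with $\nu_1=\max_i\nu_i=1$, and let $s=\sum_i\nu_i$. If $s=1$, then $\xi_p(\nu)=0$. Let $s\geq2$. The class $t\equiv-h_1\pmod p$ contributes at most $1$ to the mean, since the other factors have modulus $1$ there. On the remaining classes $|c_p(t+h_1)|=1$, so they contribute at most $2p^{s-2}$. In either case, $\xi_p(\nu)\leq3p^{-2}$.

We insert the factor $(q_1/Q)^{1/4}\geq1$ and use \eqref{eq:local} for all other tuples. The sum over the $q_i$ is then at most
\[
Q^{-1/4}\prod_{p\leq2Q}\sum_\nu p^{\nu_1/4}\xi_p(\nu)\ll Q^{-1/4}\,O(1)^{\omega(|\Delta|)}\prod_{p\leq2Q}\big(1+O(1/p)\big)\ll Q^{\eps-1/4},
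\]
because $|\Delta|\leq Q$. This proves \eqref{eq:corr}.

Only $O(H^{K/2})$ tuples $(h_i)$ have no isolated entry, and $H^{K/2}\leq Q^{1/4}$. So for each $w\in\mathcal W_H$, expanding the $K$-th power gives
\[
\E_{t\leq T}\Big|\E_{h\leq H}w_h\,\mathcal G(t+h)\Big|^K\ll Q^\eps H^{-K/2}.
\]
We have $|\mathcal G|\leq 2Q$ and $\E_{t\leq2T}|\mathcal G(t)|\ll Q^\eps$. Averaging over shifts and replacing each block of $a$ by a nearby element of $\mathcal W_H$, we obtain
\begin{align*}
\Big|\E_{t\leq T}\mathcal G(t)a(t)\Big|
&\leq\E_{t\leq T}\max_{w\in\mathcal W_H}\Big|\E_{h\leq H}w_h\,\mathcal G(t+h)\Big|+O\Big(\frac{Q^\eps}H+\frac{HQ}T\Big)\\
&\ll\big(H^CQ^\eps H^{-K/2}\big)^{1/K}+\frac{Q^\eps}H\ll Q^\eps H^{-1/4}.
\end{align*}
Since $H^{1/4}\asymp Q^{1/(8K)}$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:small}
For every $C$ there is $\kappa\in(0,1)$ with the following property. Let $a$ have polynomial complexity with exponent $C$ and mean $\beta$ along progressions, and fix $k$. Then
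\[
\E_d\E_{j\leq T/d}a(dj)\to\beta\qquad\text{as }T\to\infty,
\]
uniformly over all $k$-spread random integers $d\leq T^\kappa$.
\end{prop}

\begin{proof}
Take $\kappa=1/(2K+1)$, with $K$ as in Lemma \ref{lem:block}. Up to an error $O(T^{\kappa-1})$, the average equals
\[
\E_d\E_{t\leq T}d\,1_{d\mid t}\,a(t)=\sum_{q\leq T^\kappa}\PP(q\mid d)\E_{t\leq T}c_q(t)a(t).
\]
The term $q=1$ tends to $\beta$, and each fixed term with $q>1$ tends to $0$. By Lemma \ref{lem:block} and the divisor bound, the terms with $Q<q\leq2Q$ contribute $O(Q^{-1/(10K)})$. This bound is summable over powers of $2$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}

In Sections \ref{ss:linear}--\ref{ss:poly}, the sequence $a$ is admissible and $b(t)=a(t)g(\Omega(t))$. After rescaling, we assume that $|a|,|g|\leq1$. Set
\[
\varphi^*(L)=\sup\{|\varphi(\ell,\ell')|:\ \ell,\ell'>L,\ \ell\neq\ell'\},
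\]
so that $\varphi^*(L)\to0$ as $L\to\infty$.

\subsection{Linear Sums}\label{ss:linear}

\begin{prop}\label{prop:linear}
Fix $k\geq2$, $W\in\N$ and $r\in\Z$. As $\min(N_1,\dots,N_k)\to\infty$,
\[
\E_{m_2\leq N_2}\cdots\E_{m_k\leq N_k}\Big|\E_{m_1\leq N_1}1_{m_1\equiv r\ (\mathrm{mod}\ W)}\,b(m_1\cdots m_k)\Big|\to0.
\]
\end{prop}

\begin{proof}
The sequences $a_{\ell,\ell'}$ have a common complexity exponent. Let $\kappa$ be given by Proposition \ref{prop:small} for this exponent. Fix $\eps\in(0,1)$ and let $C$ be given by Proposition \ref{prop:dom}. Then choose $L$ so large that $C(1/L+\varphi^*(L))\leq\eps$.

Apply Lemma \ref{lem:TK}, with $\eta=\eps$, to the average over $m_1$. For $\ell\in\mathcal P_i$, neither the class of $\ell m_1$ modulo $W$ nor $\Omega(\ell m_1\cdots m_k)$ depends on $\ell$. Hence the quantity to be estimated is at most
\[
3\eps+2\max_i\E_{m_1\leq N_1/L_i}\E_{m_2\leq N_2}\cdots\E_{m_k\leq N_k}F_i(m_1\cdots m_k),\qquad F_i(t)=\Big|\E_{\ell\in\mathcal P_i}a(\ell t)\Big|.
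\]
By Proposition \ref{prop:dom}, with $T=N_1\cdots N_k/L_i$, the average of $F_i^2$ is at most
\[
\eps+C\E_{\ell,\ell'\in\mathcal P_i}\E_d\E_{j\leq T/d}a_{\ell,\ell'}(dj)\leq\eps+C\big(1/L+\varphi^*(L)+o(1)\big)\leq2\eps+o(1).
\]
Here we bounded the diagonal terms trivially and applied Proposition \ref{prop:small} to each of the finitely many remaining terms. By Cauchy--Schwarz, the limit superior in the proposition is at most $3\eps+2\sqrt{2\eps}$. Since $\eps$ is arbitrary, this proves the claim.
\end{proof}

\subsection{Proof of Equation \eqref{eq:bil}}
Suppose that $a$ is doubly admissible. By Cauchy--Schwarz and Lemma \ref{lem:TK} with $W=1$,
\[
\Big|\E_{m\leq M}\E_{n\leq N}\alpha_m\beta_nb(mn)\Big|^2\leq\E_{m,m'\leq M}\Big|\E_{n\leq N}b(mn)\overline{b(m'n)}\Big|\leq3\eta+2\max_i\Sigma_i,
\]
where
\[
\Sigma_i=\E_{m,m'\leq M}\E_{n\leq N/L_i}\Big|\E_{\ell\in\mathcal P_i}a(\ell mn)\overline{a(\ell m'n)}\Big|.
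\]
Applying Cauchy--Schwarz again and regrouping the four factors gives
\[
\Sigma_i^2\leq\E_{\ell,\ell'\in\mathcal P_i}\E_{n\leq N/L_i}\Big|\E_{m\leq M}a_{\ell,\ell'}(mn)\Big|^2.
\]
For $\ell\neq\ell'$, apply Proposition \ref{prop:linear}, with $k=2$ and $g=1$, to the admissible sequence $a_{\ell,\ell'}-\varphi(\ell,\ell')$. It shows that the average over $n$ tends to $|\varphi(\ell,\ell')|^2$. Thus $\limsup\Sigma_i^2\leq1/L+\varphi^*(L)^2$. Letting $\eta\to0$ and $L\to\infty$ proves \eqref{eq:bil}. \qed

\subsection{Changing the Direction}
For $\Psi:\Z^k\to\CC$, $v\in\Z^k$ and $J\geq1$, set
\[
A_v^J\Psi(n)=\E_{j\leq J}\Psi(n+jv).
\]
On $\ell^2(\Z^k)$, this operator has Fourier multiplier $\theta\mapsto D_J(v\cdot\theta)$, where $D_J(\alpha)=\E_{j\leq J}e^{2\pi ij\alpha}$. We have
\begin{equation}\label{eq:kernel}
|D_J(\alpha)|\leq\frac1{J\|\alpha\|},\qquad\text{and}\qquad|D_J(\alpha)|\geq\frac12\ \text{ if }\|\alpha\|\leq\frac1{6J}.
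\end{equation}
Let $\mathbf e=(1,0,\dots,0)$ and $\one=(1,\dots,1)$.

\begin{lemma}\label{lem:dir}
Let $V\subset\Z^k$ be a finite set with $|V|\geq R\geq3$, and suppose that the span of any three distinct elements of $V$ contains $\mathbf e$. Let $Q_0\in\N$. Then there are a multiple $Q$ of $Q_0$ and $c>0$ such that, for all $J\geq\max(1,1/c)$ and $\Psi\in\ell^2(\Z^k)$,
\[
\E_{v\in V}\|A_v^J\Psi\|_2^2\leq\frac3R\|\Psi\|_2^2+4\|A_{Q\mathbf e}^{cJ}\Psi\|_2^2.
\]
\end{lemma}

\begin{proof}
Choose a positive multiple $Q$ of $Q_0$ and a number $B$ such that $Q\mathbf e$ is an integer combination of each triple from $V$, with coefficients of total size at most $B$. Set $c=1/(6B\sqrt R)$. If $|D_J(v\cdot\theta)|^2>1/R$ for three elements $v\in V$, then \eqref{eq:kernel} gives $\|Q\theta_1\|\leq B\sqrt R/J$, and so $4|D_{cJ}(Q\theta_1)|^2\geq1$. Otherwise, $\E_{v\in V}|D_J(v\cdot\theta)|^2\leq3/R$. The lemma now follows from Plancherel's theorem.
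\end{proof}

For $m\in\N^k$, set $\Phi(m)=b(m_1\cdots m_k)$. The next proposition is the main step towards the polynomial averages.

\begin{prop}\label{prop:diag}
For every $\eps>0$ there is $W_0\in\N$ such that, for every positive multiple $W$ of $W_0$ and every $0<\delta\leq1/W$,
\[
\limsup_{N\to\infty}\frac1{N^k}\sum_{m\in[2N]^k}\big|A_{W\one}^{\delta N}\Phi(m)\big|\leq\eps.
\]
\end{prop}

\begin{proof}
Let $R$ be large in terms of $\eps$ and $k$, and let $z$ be large in terms of $R$. Set $\Pi=\prod_{p\leq z}p$, $W_0=\Pi^3$ and $J=\delta N$. The parameters $R,z,W,\delta$ stay fixed as $N\to\infty$.

\smallskip
\noindent\textbf{Step 1: sorting by small prime factors.} Given $m$, let $s$ be the product of the primes $p\leq z$ with $p\,\|\,m_1m_2$, and let $\sigma=\gcd(s,m_1)$. The vectors $m$ with given $(s,\sigma)$ are exactly those of the form
\begin{equation}\label{eq:param}
m=\big(\sigma n_1,\ (s/\sigma)n_2,\ n_3,\dots,n_k\big),\qquad n\in\mathcal C_s\cap\N^k.
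\end{equation}
Here $\mathcal C_s$ is the set of $n\in\Z^k$ such that $n_1n_2$ is coprime to $s$ and no prime $p\leq z$ divides $n_1n_2$ exactly once. The set $\mathcal C_s$ is periodic modulo $\Pi^2$ and does not depend on $\sigma$. Let $\rho_s$ be its density. For uniform $m\in[2N]^k$, the pair $(s,\sigma)$ has limiting probability $\rho_s/s$. In particular,
\begin{equation}\label{eq:total}
\sum_{s\mid\Pi}\tau(s)\frac{\rho_s}s=1,
\end{equation}
and in the limit, $\sigma$ is uniformly distributed among the divisors of $s$.

Split these divisors into the classes $\mathcal D(s,U)=\{\sigma\mid s:\ U\leq\sigma<2U\}$, where $U$ runs over the powers of $2$. Call a class \emph{rich} if it has at least $R$ elements. The proportion of divisors of $s$ outside the rich classes is at most $R(1+\log_2s)2^{-\omega(s)}$.

In the limiting distribution, the primes $p\leq z$ divide $s$ independently, each with probability $\frac2p(1-\frac1p)^2$. By the inequalities of Chebyshev and Markov,
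\[
\omega(s)\geq1.8\log\log z\qquad\text{and}\qquad\log s\leq(\log z)^{1.1}
\]
with probability tending to $1$ as $z\to\infty$. Since $1.8\log2>1.1$, we can choose $z$ so that at most $(\eps/2+o(1))N^k$ vectors $m\in[2N]^k$ have $\sigma$ outside the rich classes. We bound their contribution trivially.

\smallskip
\noindent\textbf{Step 2: one function, many directions.} Fix a rich class $\mathcal D=\mathcal D(s,U)$, and define
\[
\mathcal B=\mathcal C_s\cap\big([3N/U]\times[6NU/s]\times[3N]^{k-2}\big).
\]
Let $\Psi(n)=b(sn_1\cdots n_k)$ for $n\in\mathcal B$, and $\Psi(n)=0$ otherwise. Note that $|\mathcal B|\sim2(3N)^k\rho_s/s$. For $\sigma\in\mathcal D$, set
\[
v_\sigma=W\cdot\big(1/\sigma,\ \sigma/s,\ 1,\dots,1\big)\in\Pi^2\Z^k.
\]
Under \eqref{eq:param}, adding $W\one$ to $m$ corresponds to adding $v_\sigma$ to $n$. If $m\in[2N]^k$ and $0\leq j\leq J$, then $m+jW\one\in[3N]^k$, and so $n+jv_\sigma\in\mathcal B$. Therefore $A^J_{W\one}\Phi(m)=A^J_{v_\sigma}\Psi(n)$. By Cauchy--Schwarz, the contribution of $\mathcal D$ is at most
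\begin{equation}\label{eq:class}
\sum_{\sigma\in\mathcal D}\sum_{n\in\mathcal B}|A^J_{v_\sigma}\Psi(n)|\leq|\mathcal D|\,|\mathcal B|^{1/2}\Big(\E_{\sigma\in\mathcal D}\|A^J_{v_\sigma}\Psi\|_2^2\Big)^{1/2}.
\end{equation}

If $k=2$, any two of the vectors $v_\sigma$ span $\R^2$. If $k\geq3$, any three of them span the space $\{\xi\in\R^k:\xi_3=\dots=\xi_k\}$, by the Vandermonde determinant. In both cases Lemma \ref{lem:dir} applies with $Q_0=\Pi^2$, and gives
\begin{equation}\label{eq:applied}
\E_{\sigma\in\mathcal D}\|A^J_{v_\sigma}\Psi\|_2^2\leq\frac3R|\mathcal B|+4\|A^{cJ}_{Q\mathbf e}\Psi\|_2^2.
\end{equation}

\smallskip
\noindent\textbf{Step 3: the coordinate direction.} We claim that the last term is $o(N^k)$. The function $A^{cJ}_{Q\mathbf e}\Psi$ is bounded by $1$. It vanishes unless $|n_1|=O(N)$ and $(n_2,\dots,n_k)\in[6NU/s]\times[3N]^{k-2}$. Since $\mathcal C_s$ is invariant under translation by $Q\mathbf e$, for such $n$ we have
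\[
|A^{cJ}_{Q\mathbf e}\Psi(n)|\ll\frac1N\Big|\sum_{\substack{t\in I\\ t\equiv n_1\ (\mathrm{mod}\ Q)}}b(t\cdot sn_2\cdot n_3\cdots n_k)\Big|,
\]
where $I\subseteq[3N]$ is an interval depending only on $n_1$. Write $I$ as a difference of two initial segments. Segments shorter than $\sqrt N$ are negligible, and to the others we apply Proposition \ref{prop:linear}. The restriction of $m_2=sn_2$ to multiples of $s$ costs only a constant factor. So the sum over $n_2,\dots,n_k$ is $o(N^{k-1})$, uniformly in $n_1$, which proves the claim.

By \eqref{eq:class} and \eqref{eq:applied}, the class $\mathcal D$ contributes at most $|\mathcal D||\mathcal B|\sqrt{3/R}+o(N^k)$. By \eqref{eq:total}, the rich classes together contribute at most $(2\cdot3^k\sqrt{3/R}+o(1))N^k$. For large $R$ this is at most $(\eps/2+o(1))N^k$, as required.
\end{proof}

\subsection{Proof of Equations \eqref{eq:int} and \eqref{eq:prime}}\label{ss:poly}
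Fix $\eps\in(0,1)$ and let $W_0$ be given by Proposition \ref{prop:diag}.

For \eqref{eq:int}, take $W=W_0$ and $J=\eps N/W$. The inner sum in \eqref{eq:int} is $\sum_{n\leq N}\Phi((0,h)+n\one)$. Shifting $n$ by $jW\leq\eps N$ changes it by at most $2\eps N$. We average over $j\leq J$ and note that the points $(0,h)+n\one$ are distinct elements of $[2N]^k$. The left-hand side of \eqref{eq:int} is therefore at most
\[
\sum_{m\in[2N]^k}|A^J_{W\one}\Phi(m)|+2\eps N^k\leq(3\eps+o(1))N^k.
\]
This proves \eqref{eq:int}.

For \eqref{eq:prime}, let $B$ be given by Lemma \ref{lem:vino}, and take $W=B!\,W_0$ and $J=\eps N/(6BW)$. If $|\E_{p\leq N}e^{2\pi ip\alpha}|>\eps$, then $\|W\alpha\|\leq WB/N\leq1/(6J)$. So by \eqref{eq:kernel},
\[
\Big|\E_{p\leq N}e^{2\pi ip\alpha}\Big|^2\leq\eps^2+4|D_J(W\alpha)|^2\qquad\text{for all }\alpha.
\]
Let $\Psi$ equal $\Phi$ on $[2N]^k$ and $0$ elsewhere. By Plancherel's theorem,
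\[
\sum_{h\in[N]^k}\Big|\E_{p\leq N}\Phi(h+p\one)\Big|^2\leq\eps^2\|\Psi\|_2^2+4\|A^J_{W\one}\Psi\|_2^2.
\]
Outside a set of $O_k(JWN^{k-1})=O_k(\eps N^k)$ points near the boundary of the box, $A^J_{W\one}\Psi$ agrees with $A^J_{W\one}\Phi$ on $[2N]^k$ and vanishes elsewhere. By Proposition \ref{prop:diag}, the right-hand side is $O_k(\eps N^k)$ for large $N$. Equation \eqref{eq:prime} follows by Cauchy--Schwarz, and Theorem \ref{thm:criterion} is proved. \qed

\subsection{Necessity of the Complexity Assumption}\label{ss:counter}

\begin{prop}
There is a sequence $a:\N\to\{0,1\}$ satisfying {\rm(A2)} and {\rm(A3)}, with $\varphi=0$, for which \eqref{eq:int} and \eqref{eq:bil} fail with $b=a$.
\end{prop}

\begin{proof}
Let $a(t)=1$ if $t\geq16$ and $\Omega(t)>\frac32\log\log t$, and let $a(t)=0$ otherwise. By the Hardy--Ramanujan theorem \cite{HR}, the support of $a$ has density zero. Hence every $a_{\ell,\ell'}$ has mean $0$ along progressions. By the same theorem, $\Omega(m_1\cdots m_k)\geq1.9\log\log N$ for all but $o(N^k)$ vectors $m\in[2N]^k$, while $\log\log(m_1\cdots m_k)\leq\log\log N+O_k(1)$. So $a(m_1\cdots m_k)=1$ for almost all such $m$. This contradicts \eqref{eq:int}, and also \eqref{eq:bil} with $M=N$.
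\end{proof}

\section{Background on unipotent flows}

We use two rigidity theorems. In both, $G'$ is a connected Lie group and $X'=G'/\Gamma'$ has finite volume.

\begin{theorem}[Ratner \cite{Ratner}]\label{thm:ratner}
Let $(v_t)\subset G'$ be an $\Ad$-unipotent one-parameter subgroup and let $y\in X'$. The closure of $\{v_ty\}$ is the orbit $Hy$ of a closed connected subgroup $H\supseteq(v_t)$. It carries an $H$-invariant probability measure $\lambda$, which is ergodic for $(v_t)$, and $\frac1T\int_0^T\delta_{v_ty}\,dt\to\lambda$ weakly.
\end{theorem}

\begin{theorem}[Mozes--Shah {\cite[Theorem 1.1]{MS}}]\label{thm:MS}
For each $j$, let $\lambda_j$ be an ergodic invariant probability measure for an $\Ad$-unipotent one-parameter subgroup of $G'$. Suppose that $\lambda_j$ converges to a probability measure $\lambda$, and let $y\in\supp\lambda$. Then $\supp\lambda=\Lambda y$, where $\Lambda\subseteq G'$ is the stabilizer of $\lambda$. Moreover, if $g_j\to e$ and the point $g_jy\in\supp\lambda_j$ is generic for $\lambda_j$, then $\supp\lambda_j\subseteq g_j\supp\lambda$ for all large $j$.
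\end{theorem}

Call $(G,X,(u_t),x)$ a \emph{semisimple system} if it satisfies the hypotheses of Theorem \ref{thm:poly}. By Theorem \ref{thm:ratner}, the flow is then ergodic for $\mu_X$ and the point $x$ is generic. The next two lemmas are known in essence. For results of this kind proved through the classification of joinings, see \cite{BSZ, Peckner}. We include short proofs because we need to iterate them.

\begin{lemma}\label{lem:discrete}
In a semisimple system, for every $F\in C_b(X)$, the sequence $F(u_nx)$ has mean $\mu_X(F)$ along progressions.
\end{lemma}

\begin{proof}
By the Jacobson--Morozov theorem, there is a one-parameter subgroup $(g_s)$ with $g_su_tg_{-s}=u_{e^st}$. If the flow had an eigenfunction with non-zero frequency, its translates by the $g_s$ would form an uncountable orthogonal family in $L^2(\mu_X)$. Hence the flow is weakly mixing, and so it is disjoint from the rotation flow on $\R/W\Z$. It follows that $(u_tx,\ t\bmod W)$ equidistributes with respect to the product measure.

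For $F\in C_c(X)$, we restrict to $t\in[r,r+\eta]+W\Z$ and let $\eta\to0$, using uniform continuity. This gives $\E_{n\leq N}F(u_{Wn+r}x)\to\mu_X(F)$. Since $\mu_X$ is a probability measure, the convergence extends to $C_b(X)$.
\end{proof}

For primes $\ell\neq\ell'$, apply Theorem \ref{thm:ratner} to the flow $(u_{\ell t},u_{\ell't})$ and the point $(x,x)$. We denote the resulting group, orbit closure and measure by $H_{\ell,\ell'}$, $Y_{\ell,\ell'}$ and $\lambda_{\ell,\ell'}$. Both marginals of $\lambda_{\ell,\ell'}$ equal $\mu_X$.

\begin{lemma}\label{lem:joining}
Let $(G,X,(u_t),x)$ be a semisimple system.
\begin{enumerate}
\item[(i)] $(H_{\ell,\ell'},Y_{\ell,\ell'},(u_{\ell t},u_{\ell't}),(x,x))$ is a semisimple system.
\item[(ii)] $\lambda_{\ell,\ell'}\to\mu_X\otimes\mu_X$ weakly as $\min(\ell,\ell')\to\infty$ with $\ell\neq\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak g$ and $\mathfrak h$ be the Lie algebras of $G$ and $H_{\ell,\ell'}$. Since the marginals equal $\mu_X$, both projections $\mathfrak h\to\mathfrak g$ are onto. They map the radical of $\mathfrak h$ to solvable ideals of $\mathfrak g$, which are zero. So $\mathfrak h$ is semisimple, and (i) follows.

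For (ii), note that the measures $\lambda_{\ell,\ell'}$ are tight, because their marginals are fixed. Suppose that $\lambda_j=\lambda_{\ell_j,\ell_j'}\to\lambda$, where $\min(\ell_j,\ell_j')\to\infty$. Passing to a subsequence, we may assume that the ratios $\ell_j/\ell_j'$ are distinct.

Pick $y\in\supp\lambda$. Generic points of $\lambda_j$ are dense in its support, so there are $g_j\to e$ as in Theorem \ref{thm:MS}. Since $(x,x)\in\supp\lambda_j$, we get $g_j^{-1}(x,x)\in\supp\lambda$ for large $j$. Hence $(x,x)\in\supp\lambda$.

Now apply Theorem \ref{thm:MS} with $y=(x,x)$ and $g_j=e$. For large $j$, the orbit of $(x,x)$ under $(u_{\ell_jt},u_{\ell_j't})$ lies in $\Lambda(x,x)$. The stabilizer of $(x,x)$ is countable, so this one-parameter subgroup lies in countably many cosets of $\Lambda$. Being connected, it lies in $\Lambda$. Two such subgroups with different ratios generate a group containing $(u_t,e)$ for all $t$.

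Consequently, for $0\leq\psi\in C_b(X)$, the measure $F\mapsto\lambda(F\otimes\psi)$ is $(u_t)$-invariant. It is also absolutely continuous with respect to $\mu_X$, so by ergodicity it equals $\mu_X(\psi)\mu_X$. Thus $\lambda=\mu_X\otimes\mu_X$.
\end{proof}

\section{Proof of Theorem \ref{thm:poly} and Theorem \ref{thm:bilinear}}

It remains to verify the hypotheses of Theorem \ref{thm:criterion}.

\begin{prop}\label{prop:adm}
Let $(G,X,(u_t),x)$ be a semisimple system and let $f\in C_c^\infty(X)$. Then $a(n)=f(u_nx)-\mu_X(f)$ is doubly admissible.
\end{prop}

\begin{proof}
We first check (A1). Let $D=\dim G$, so that $\|\Ad u_t\|\ll(1+|t|)^D$. Given $H$, cover $\supp f$ by $O(H^{D(D+1)})$ sets of the form $\{\exp(Z)y_i:\|Z\|\leq H^{-D-1}\}$. Consider a block $(f(u_hy))_{h\leq H}$ that is not identically zero. Then $u_{h_0}y=\exp(Z)y_i$ for some $h_0\leq H$, some $i$ and some such $Z$. For all $h\leq H$,
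\[
f(u_hy)=f\big(\exp(\Ad(u_{h-h_0})Z)\,u_{h-h_0}y_i\big)=f(u_{h-h_0}y_i)+O(1/H).
\]
So the pair $(h_0,i)$ determines the block up to $O(1/H)$, which proves (A1).

Next, consider any semisimple system and any bounded continuous function $F$ of mean zero on it. By Lemma \ref{lem:joining}(i) and Lemma \ref{lem:discrete}, the sequence $F(u_nx)$ satisfies (A2), with $\varphi(\ell,\ell')=\lambda_{\ell,\ell'}(F\otimes\overline F)$. By Lemma \ref{lem:joining}(ii), it satisfies (A3).

Taking $F=f-\mu_X(f)$ shows that $a$ is admissible. The sequence $a_{\ell,\ell'}-\varphi(\ell,\ell')$ has polynomial complexity. It is obtained from the mean zero function $F\otimes\overline F-\varphi(\ell,\ell')$ on the semisimple system of Lemma \ref{lem:joining}(i), so it also satisfies (A2) and (A3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Choose $f_1,f_2,\ldots\in C_c^\infty(X)$, bounded by $1$, whose span is uniformly dense in $C_c(X)$. Let $\nu_{N,h}$ be the empirical measure in part (i), and set
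\[
\Delta_{N,h}=\sum_i2^{-i}|\nu_{N,h}(f_i)-\mu_X(f_i)|.
\]
By Proposition \ref{prop:adm} and \eqref{eq:int}, we have $\eps_N:=\E_h\Delta_{N,h}\to0$. Let $\mathcal H_N=\{h:\Delta_{N,h}\leq\sqrt{\eps_N}\}$. By Markov's inequality, $|\mathcal H_N|\sim N^{k-1}$.

For any choice of $h^{(N)}\in\mathcal H_N$, the measures $\nu_{N,h^{(N)}}$ converge to $\mu_X$ on $C_c(X)$. Since $\mu_X$ is a probability measure, they converge on $C_b(X)$. This proves (i). Part (ii) follows in the same way from \eqref{eq:prime}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
By Proposition \ref{prop:adm} and \eqref{eq:bil}, the theorem holds for $f'-\mu_X(f')$ whenever $f'\in C_c^\infty(X)$. Taking $\alpha_m=\beta_n=1$ shows that the distribution of $u_{mn}x$ over $[M]\times[N]$ converges weakly to $\mu_X$. Given $f\in C_b(X)$ of mean zero and $\eps>0$, choose $f'\in C_c^\infty(X)$ with $\mu_X(|f-f'|)<\eps$. Then $|\mu_X(f')|<\eps$, and the average of $|f-f'|(u_{mn}x)$ is eventually less than $\eps$. So the limit superior in the theorem is at most $2\eps$.
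\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:prog} and \ref{cor:omega}]
For Corollary \ref{cor:prog}, we may assume that $\mu_X(f)=0$. Part (i) is Theorem \ref{thm:bilinear} with $\alpha=1_A$ and $\beta=1_B$. For part (ii), take $\beta=1$ and choose $\alpha_d$ to remove the absolute values. This shows that the average is less than $\eps$ once $D,N\geq D_0(\eps)$. The finitely many cases $D<D_0(\eps)$ follow from Lemma \ref{lem:discrete}.

The second statement of Corollary \ref{cor:omega} follows in the same way, with $\beta_n=\psi(S^{\Omega(n)}y)$. For the first, apply \eqref{eq:int} with $g(j)=\psi(S^jy)$ for $j\geq0$. This treats $f'-\mu_X(f')$ for $f'\in C_c^\infty(X)$. By Theorem \ref{thm:poly}, the distribution of $u_{P_h(n)}x$ over all $(h,n)$ converges weakly to $\mu_X$, so the general case follows by the approximation in the previous proof.
\end{proof}

\end{document}
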